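\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Out}{\mathrm{Out}(F_N)}
\newcommand{\GL}{\mathcal{GL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\PAT}{\mathcal{PAT}}
\newcommand{\FF}{\mathcal{FF}_N}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Borel dimension and hyperfiniteness]{Borel dimension and hyperfiniteness for boundary actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the covers of Bartels and Bestvina, we show that the mapping class group of a finite type surface acts with finite Borel asymptotic dimension on the space of all geodesic laminations, and hence on the Gromov boundaries of the arc graph and the curve graph. This strengthens the hyperfiniteness theorem of Przytycki and Sabok. We also prove hyperfiniteness for the action of $\Out$ on the boundary of the free factor graph. Finally, for every acylindrical action of a countable group on a separable hyperbolic space, we show that the boundary action is universally amenable.
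\end{abstract}

\maketitle

\section{Introduction}

Consider a Borel action of a countable group $G$ on a standard Borel space $Z$. We call the action \emph{hyperfinite} if its orbit equivalence relation is an increasing union of Borel equivalence relations with finite classes. If $G$ is finitely generated, then the orbits carry Schreier graph metrics. The \emph{Borel asymptotic dimension} of the action is the least $d$ with the following property: for each $r$ there is a Borel equivalence relation on $Z$ with uniformly bounded classes, such that each $r$-ball meets at most $d+1$ of them. Finite Borel asymptotic dimension implies hyperfiniteness \cite[Thm~1.7]{CJMST}, but not conversely.

Let $S$ be an oriented finite type surface with $\chi(S)<0$. Przytycki and Sabok \cite{PS} proved hyperfiniteness for three actions of the mapping class group $\Mod(S)$: on the boundary of the arc graph $\mathcal A(S)$ (when $S$ has punctures), on the boundary of the curve graph $\mathcal C(S)$, and on the space of complete geodesic laminations. All three spaces are subsets of the space $\GL(S)$ of all geodesic laminations. We strengthen the conclusion and extend it to the whole of $\GL(S)$, as well as to the Thurston boundary $\PML(S)$.

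\begin{thm}\label{thm:mod}
The actions of $\Mod(S)$ on $\partial\mathcal A(S)$, $\partial\mathcal C(S)$, $\GL(S)$ and $\PML(S)$ have finite Borel asymptotic dimension.
\end{thm}

Once finite, the Borel asymptotic dimension equals the ordinary asymptotic dimension of the Schreier graph \cite[Thm~1.1]{CJMST}. Thus on the free part of any of these actions, if it is nonempty, the dimension is exactly $\operatorname{asdim}\Mod(S)$, the smallest possible value.

Our second result is the analogue of the theorem of \cite{PS} for the free factor graph $\FF$ of the free group $F_N$, where $N\geq 3$.

\begin{thm}\label{thm:out}
The actions of $\Out$ on $\partial\FF$ and on the space of projective arational trees are hyperfinite.
\end{thm}

An isometric action is \emph{acylindrical} if for each $\varepsilon$ there are $R,M$ such that, for any two points at distance $\geq R$, at most $M$ group elements move both of them by $\leq\varepsilon$. The action on $\mathcal C(S)$ is the model example \cite{Bow}. Our third result holds for all such actions.

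\begin{thm}\label{thm:acyl}
Let a countable group $G$ act acylindrically on a separable geodesic hyperbolic space $X$. Then the action of $G$ on $\partial X$ is universally amenable. In particular, for each Borel probability measure on $\partial X$, this action is hyperfinite on an invariant Borel set of full measure.
\end{thm}

We were not able to decide whether the null set in Theorem~\ref{thm:acyl} can be dispensed with. By the theorem, an example where it cannot would be a universally amenable equivalence relation that is not hyperfinite. The existence of such a relation is a long-standing open problem.

\subsection{Amenability}\label{sec:amen}
Let $\mu$ be a quasi-invariant probability measure on~$Z$. The action is \emph{$\mu$-amenable} if for each finite $K\subset G$ and $\varepsilon>0$ there is a Borel map $m\colon Z\to\Prob(G)$ with
\begin{equation}\label{eq:reiter}
\int\|s\,m(z)-m(sz)\|_1\,d\mu(z)<\varepsilon\qquad\text{for all }s\in K.
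\end{equation}
This is equivalent to Zimmer's definition, see \cite{ADR}. It implies hyperfiniteness off a null set \cite{CFW}. The action is \emph{universally amenable} if it is $\mu$-amenable for all such $\mu$. Every probability measure is absolutely continuous with respect to a quasi-invariant one, so the second assertion of Theorem~\ref{thm:acyl} follows from the first.

Amenability of the boundary action is due to Adams \cite{Ada} for hyperbolic groups. Kaimanovich \cite{Kai} treated proper hyperbolic spaces under a growth condition, and showed that some hypothesis is necessary. The case of the curve graph is due to Hamenst\"adt \cite{Ham} and Kida \cite{Kid}. That of the free factor graph is due to Bestvina, Guirardel and Horbez \cite{BGH}, see also \cite[\S7]{GHL}. These proofs rely on finiteness properties of preferred paths going to a boundary point. The proof of Theorem~\ref{thm:acyl} uses no such paths. Instead, we show that a reversible random walk along the orbits in $\partial X$ reveals only a sublinear amount of information about its starting point. The idea of deducing invariance from vanishing entropy is familiar from the work of Kaimanovich and Vershik \cite{KV} and of Ledrappier \cite{Led}.

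\subsection{Hyperfiniteness}
Boundary actions were shown to be hyperfinite by Dougherty, Jackson and Kechris \cite{DJK} for free groups, by Huang, Sabok and Shinko \cite{HSS} for cubulated hyperbolic groups, and by Marquis and Sabok \cite{MS} for all hyperbolic groups. Naryshkin and Vaccaro \cite{NV} improved the last result to finite Borel asymptotic dimension. Theorem~\ref{thm:mod} is the corresponding improvement of \cite{PS}. Its geometric input is a theorem of Bartels and Bestvina \cite{BB}, and our induction on subsurfaces is modelled on their proof of the Farrell--Jones conjecture for $\Mod(S)$.

Oyakawa \cite{Oya} proved that each countable acylindrically hyperbolic group has \emph{some} non-elementary acylindrical action with hyperfinite boundary action. Hyperfiniteness is also known for acylindrical actions on trees \cite{KOSS}, for a class of graphical small cancellation groups \cite{KOO}, and for certain tree-like combinations \cite{KM}. For $\partial\FF$ we are aware only of amenability. Theorem~\ref{thm:out} combines the factorisation lemma of \cite{BGH} with a coding by tails, as in \cite{PS}.

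We will use freely the following facts \cite[Prop~1.3]{JKL}. Among countable Borel equivalence relations, hyperfiniteness passes to subrelations, to pullbacks under Borel maps, to countable unions of invariant Borel sets, and from a Borel set to its saturation. It also passes from $E'$ to $E\supseteq E'$ if $E'$ has \emph{finite index} in $E$, meaning that each $E$-class contains finitely many $E'$-classes.

\smallskip

\textbf{Organisation.} Section~\ref{sec:lam} collects what we need about surfaces. Section~\ref{sec:key} contains two lemmas on Borel dimension and one on subsurface projections, from which we deduce Theorem~\ref{thm:mod} in Section~\ref{sec:dim}. Theorem~\ref{thm:out} is proved in Section~\ref{sec:trees}. Section~\ref{sec:acyl}, which can be read independently, is devoted to Theorem~\ref{thm:acyl}.

\section{Laminations and covers}\label{sec:lam}

\subsection{Laminations and subsurfaces}\label{sec:subs}
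Equip $S$ with a complete hyperbolic metric of finite area. Curves are simple, essential and non-peripheral, and geodesic laminations are compact. With the Hausdorff topology, $\GL(S)$ is a compact metrisable space. Each half-leaf of a geodesic lamination accumulates on a minimal sublamination. Each minimal lamination carries a transverse measure, and the number of projective classes of ergodic transverse measures on a lamination is bounded in terms of $S$. See \cite{CEG,PH}.

By \cite{Kla} and \cite{Pho}, the spaces $\partial\mathcal C(S)$ and $\partial\mathcal A(S)$ admit equivariant injections $z\mapsto L_z$ into $\GL(S)$ such that, whenever $z_i\to z$, each Hausdorff accumulation point of $(L_{z_i})$ contains $L_z$. Hence for open $O\subseteq S$ the condition $L_z\cap O\neq\emptyset$ is open in $z$. Such conditions generate the Borel sets of $\GL(S)$, so both injections are Borel. For the same reason, the support map $\PML(S)\to\GL(S)$ is Borel.

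A \emph{subsurface} $Y$ is a union of components of $S\setminus\Delta$, where $\Delta$ is a possibly empty geodesic multicurve. Let $\Mod_Y\leq\Mod(S)$ consist of the classes of homeomorphisms with compact support in $Y$. We regard a component $W$ of $Y$ as a punctured surface, of genus $g$ with $n$ punctures, and set $\xi(W)=3g-3+n$. Let $\xi(Y)$ be the sum of $\xi(W)$ over the components of $Y$.

We identify $\PML(W)$ with the set of elements of $\PML(S)$ supported in $W$. The stabiliser of $\Delta$ maps to $\Mod(S\setminus\Delta)$, with kernel generated by the Dehn twists about the curves of $\Delta$ \cite[Prop~3.20]{FM}. In particular, the kernel of the restriction map $\Mod_W\to\Mod(W)$ is central.

Abelian subgroups of $\Mod(S)$ are finitely generated, of bounded rank \cite{BLM}. Since $\Mod(S)$ is virtually torsion-free, the number of generators they require is bounded in terms of $S$.

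\subsection{Covers}

\begin{thm}[{\cite[Thm~B]{BB}}]\label{thm:BB}
Let $W$ be a connected surface with $\xi(W)\geq1$. There is $b\in\N$ such that for each finite $K\subset\Mod(W)$ there is an open cover $\mathcal U$ of $\Mod(W)\times\PML(W)$, invariant under the diagonal action, with the following properties.
\begin{enumerate}
\item Each point lies in at most $b$ members of $\mathcal U$.
\item For each $\lambda\in\PML(W)$, some member of $\mathcal U$ contains $K\times\{\lambda\}$.
\item The stabiliser of each member of $\mathcal U$ is virtually cyclic or virtually fixes a curve.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:pure}
There is $j=j(W)$ such that each stabiliser $F$ in (3) has a subgroup of index $\leq j$ that is cyclic or fixes an oriented curve. Indeed, by \cite{Iv}, the group $\Mod(W)$ has a torsion-free subgroup $\Gamma$ of finite index in which an element fixes a curve as soon as one of its nonzero powers does. Then $F\cap\Gamma$ is cyclic or fixes a curve, and we can take $j=2[\Mod(W):\Gamma]$.
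\end{rem}

\section{Key lemmas}\label{sec:key}

For the first two lemmas, fix a Borel action of a finitely generated group $G$ on a standard Borel space.

\begin{defin}
Let $H\leq G$ and let $Z$ be an $H$-invariant Borel set. An equivalence relation on $Z$ is \emph{bounded} if there is a finite $B\subset G$ such that the class of each $z$ is contained in $Bz$. Let $D(H,Z)\in\N\cup\{\infty\}$ be the least $D$ such that for each finite $K\subset H$ there is a bounded Borel equivalence relation on $Z$ for which each set $Kz$ meets at most $D$ classes.
\end{defin}

Thus the Borel asymptotic dimension of the action of $G$ on $Z$ is $D(G,Z)-1$. The value $D(H,Z)$ does not increase when we shrink $H$ or $Z$. For a partition of $Z$ into two $H$-invariant Borel sets, it is the larger of the two values. The following is the usual argument for groups of polynomial growth, cf.\ \cite{JKL,CJMST}.

\begin{lemma}\label{lem:abelian}
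If $H$ is abelian and generated by $h_1,\dots,h_m$, then $D(H,Z)\leq4^m$.
\end{lemma}

\begin{proof}
Let $Q_r=\{h_1^{n_1}\cdots h_m^{n_m}:|n_i|\leq r\}$, and choose $r\geq1$ with $K\subseteq Q_r$. Join distinct $z,z'\in Z$ by an edge if $z'\in Q_rz$. This Borel graph has bounded degree, so it has a Borel maximal independent set $V$ \cite[\S4]{KST}. Choose $v(z)\in V\cap Q_rz$ in a Borel way. The fibres of $v$ form a bounded equivalence relation, and $v(Kz)\subseteq V\cap Q_{2r}z$. The cube $[-2r,2r]^m$ is a union of $4^m$ cubes of side $r$, and each of them accounts for at most one point of $V\cap Q_{2r}z$.
\end{proof}

The next lemma transfers a dimension bound from stabilisers to the whole group.

\begin{lemma}\label{lem:transfer}
Suppose that for each finite $K\subset H$ there are an $H$-set $\Omega$ and a Borel map $\omega\colon Z\to\Omega$ with finite image such that for all $z\in Z$ we have
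\[
|\{h^{-1}\omega(hz):h\in K\}|\leq q\qquad\text{and}\qquad D(\mathrm{Stab}_H(\omega(z)),Z)\leq D.
\]
Then $D(H,Z)\leq qD$. In particular, $D(H,Z)\leq[H:H']\,D(H',Z)$ for each finite index subgroup $H'\leq H$.
\end{lemma}

\begin{proof}
Fix $K$. Choose $\omega_1,\dots,\omega_p\in\omega(Z)$ representing the distinct $H$-orbits that meet $\omega(Z)$, and let $H_i$ be their stabilisers. Write $\omega(z)=a(z)\omega_{i(z)}$, where $a(z)$ depends only on $\omega(z)$ and so ranges over a finite set $A\subset H$. Put $\bar z=a(z)^{-1}z$. Let $R_i$ be a bounded Borel equivalence relation on $Z$ witnessing $D(H_i,Z)\leq D$ for the finite set $K_i=H_i\cap A^{-1}KK^{-1}A$.

Declare $z\sim_R z'$ if $i(z)=i(z')$ and $\bar z\sim_{R_{i(z)}}\bar z'$. This is a Borel equivalence relation, and it is bounded since $A$ is finite.

Let $z\in Z$, and split $K$ into at most $q$ parts according to the value of $h^{-1}\omega(hz)$. If $h,h_0$ lie in the same part, then $\omega(hz)=hh_0^{-1}\omega(h_0z)$. Hence $i(hz)=i(h_0z)=:i$, and the element $a(hz)^{-1}hh_0^{-1}a(h_0z)$ lies in $K_i$. It maps $\overline{h_0z}$ to $\overline{hz}$. Thus each part accounts for at most $D$ classes of $R$.

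For the last assertion, take $\Omega=H/H'$ and the constant map $\omega=H'$.
\end{proof}

We now return to surfaces. We need a version of the subsurface projection of Masur and Minsky \cite{MM} that applies to all laminations.

\begin{lemma}\label{lem:proj}
There is $q=q(S)$ with the following property. Let $W$ be a connected subsurface with $\xi(W)\geq1$. Then there is a Borel set $\Lambda\subseteq\GL(S)\times\PML(W)$, invariant under the stabiliser of $W$, such that each section $\Lambda_L$ has at most $q$ elements and is nonempty if $L$ meets $W$.
\end{lemma}

\begin{proof}
We put two kinds of elements into $\Lambda_L$. The first are the projective classes of ergodic measured laminations supported in $L\cap W$.

To define the second, suppose that a leaf of $L\cap W$ is a properly embedded arc $a$ in $W$, each of whose ends either hits a boundary curve or spirals towards one. A lift of $a$ joins two distinct boundary lines of the universal cover of $W$, so $a$ is essential. Take a regular neighbourhood of the union of $a$ and the punctures of $W$ at its ends. Since $W$ is not a thrice-punctured sphere, one or two of its boundary components are essential and non-peripheral in $W$. We put these curves into $\Lambda_L$.

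Disjoint essential arcs in $W$ fall into at most $3|\chi(W)|$ isotopy classes, so $|\Lambda_L|$ is bounded in terms of $S$. Suppose that $L$ meets $W$. If $W$ contains a minimal sublamination of $L$, then $\Lambda_L$ has an element of the first kind. Otherwise each half-leaf staying in $W$ spirals towards a boundary curve, and $\Lambda_L$ has an element of the second kind.

It remains to check that $\Lambda$ is Borel. The condition $\operatorname{supp}\lambda\subseteq L$ is closed. Non-ergodic measured laminations form a $\sigma$-compact set, since they are the ones that, as geodesic currents, are sums of two non-proportional measured laminations. Finally, fix one of the countably many isotopy classes of arcs as above, and a lift of it. The two boundary lines that it joins cut off disjoint closed intervals of the circle at infinity. The class occurs in $L\cap W$ exactly when some lifted leaf of $L$ has an endpoint in each of these intervals, which is a closed condition on $L$.
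\end{proof}

\section{Borel asymptotic dimension}\label{sec:dim}

We treat the four spaces of Theorem~\ref{thm:mod} together.

\begin{prop}\label{prop:dim}
Let $Z$ be a standard Borel $\Mod(S)$-space with an equivariant Borel map $z\mapsto L_z\in\GL(S)$. Assume that $\Mod_W$ fixes $z$ whenever the subsurface $W$ is disjoint from $L_z$. Then $D(\Mod(S),Z)$ is bounded by a constant depending only on $S$.
\end{prop}

\begin{proof}
We say that a subgroup $P\leq\Mod(S)$ has \emph{level} $k$ if $P=A\cdot\Mod_Y$, where $S\setminus\Delta=Y\sqcup Y'$ is a partition into subsurfaces, $\xi(Y)\leq k$, and $A\leq\Mod_{Y'}$ is abelian. Note that $A$ commutes with $\Mod_Y$. We claim that there are constants $D_0\leq D_1\leq\cdots$, depending only on $S$, with $D(P,Z)\leq D_k$ for all $P$ of level $k$. The pure mapping class group $\Mod_S$ has level $\xi(S)$ and finite index in $\Mod(S)$, so the claim and Lemma~\ref{lem:transfer} imply the proposition.

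If $k=0$, then $\Mod_Y$ is generated by twists about curves of $\Delta$. Thus $P$ is abelian and Lemma~\ref{lem:abelian} applies.

For the inductive step, we can assume that $Y$ has a component $W$ with $\xi(W)\geq1$. Write $P=P_0\cdot\Mod_W$, where $P_0=A\cdot\Mod_{Y\setminus W}$ has level $k-1$. Partition $Z$ into the $P$-invariant Borel sets
\[
Z_0=\{z:L_z\cap W=\emptyset\},\qquad Z_1=Z\setminus Z_0.
\]
Since $\Mod_W$ acts trivially on $Z_0$, we have $D(P,Z_0)=D(P_0,Z_0)\leq D_{k-1}$.

To handle $Z_1$, let $\pi\colon P\to\Mod(W)$ be the restriction homomorphism, which is trivial on $P_0$. Given a finite $K\subset P$, let $\mathcal U$ be the cover from Theorem~\ref{thm:BB} for $\pi(K)$. We view $\mathcal U$ as a $P$-set. Since $\PML(W)$ is compact, there are $U_1,\dots,U_p\in\mathcal U$ such that each set $\pi(K)\times\{\lambda\}$ lies in one of them. By Lemma~\ref{lem:proj} and the Lusin--Novikov theorem \cite[Thm~18.10]{Kec}, there is a Borel choice of $\lambda(z)\in\Lambda_{L_z}$ for $z\in Z_1$. Let $\omega(z)$ be the first $U_i$ containing $\pi(K)\times\{\lambda(z)\}$.

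For $h\in K$ we have $(\pi(h),\lambda(hz))\in\omega(hz)$. Hence
\[
(1,h^{-1}\lambda(hz))\in h^{-1}\omega(hz),\qquad\text{where }h^{-1}\lambda(hz)\in\Lambda_{L_z}.
\]
Consequently, for fixed $z$ the expression $h^{-1}\omega(hz)$ takes at most $qb$ values.

The stabiliser of $\omega(z)$ in $P$ is $\pi^{-1}(F)$, with $F$ as in Theorem~\ref{thm:BB}(3). Let $F'\leq F$ be the subgroup of index $\leq j$ from Remark~\ref{rem:pure}. Then $\pi^{-1}(F')=P_0\cdot A'$, where $A'=\Mod_W\cap\pi^{-1}(F')$. There are two cases.
\begin{itemize}
\item If $F'$ is cyclic, then $A'$ is a central extension of a cyclic group, so it is abelian. Thus $\pi^{-1}(F')=(AA')\cdot\Mod_{Y\setminus W}$ has level $k-1$.
\item If $F'$ fixes an oriented curve $c\subset W$, then each element of $A'$ has a representative supported in $W$ that is the identity near the geodesic $c$. Thus $\pi^{-1}(F')$ lies in $A\cdot\Mod_{Y\setminus c}$, which has level $k-1$.
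\end{itemize}
In both cases $D(\pi^{-1}(F),Z_1)\leq jD_{k-1}$. Lemma~\ref{lem:transfer} now gives $D(P,Z_1)\leq qbjD_{k-1}$. There are finitely many topological types of $W$, so $b$ and $j$ are bounded in terms of $S$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
By Section~\ref{sec:subs}, each of the four spaces has an equivariant Borel map to $\GL(S)$, which is injective except in the case of $\PML(S)$. A homeomorphism supported away from a lamination preserves that lamination and each of its transverse measures. Hence Proposition~\ref{prop:dim} applies.
\end{proof}

\section{Arational trees}\label{sec:trees}

\subsection{Trees and morphisms}
In this section a \emph{tree} is an $\R$-tree $T$ with a minimal very small action of $F_N$. It is determined by its translation length function $\ell_T\in\R^{F_N}$ \cite{CM}. The free simplicial trees form the unprojectivised Outer space $cv_N$. A \emph{simplex} is the set of trees in $cv_N$ with a given underlying marked graph. Simplices form a countable locally finite family, and have finite stabilisers in $\Out$. For $U\in cv_N$, we denote by $\vol U$ the total length of $U/F_N$, and by $\sys U$ the length of its shortest essential loop.

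A tree outside $cv_N$ is \emph{arational} if each proper free factor acts freely and simplicially on its minimal subtree. Let $\PAT$ be the standard Borel space of homothety classes of arational trees. We use the following results.
\begin{enumerate}
\item[(A)] There is a continuous equivariant surjection $\PAT\to\partial\FF$ \cite{BR,H2}. The length functions of the trees in each fibre form a cone over a finite-dimensional compact simplex \cite{Gui,CHL}; see also \cite[\S7]{GHL}.
\item[(B)] An arational tree is either free, or dual to a minimal filling measured lamination on a compact surface with one boundary component \cite{Rey}. In the latter case the nontrivial point stabilisers are the conjugates of the boundary subgroup.
\item[(C)] A free tree has finitely many orbits of branch points, each of finite valence \cite{GL}.
\end{enumerate}

A \emph{morphism} is an equivariant map of trees such that each segment can be subdivided into finitely many isometrically mapped pieces. It is \emph{optimal} if each point is interior to a segment on which it is injective. Let $f\colon U_0\to T$ be an optimal morphism with $U_0\in cv_N$. Its \emph{turning class} is the set of turns (pairs of distinct directions) at branch points of $T$ that lift to $U_0$. Let $\mathcal I(f)$ be the set of $U\in cv_N$ such that $f$ is a composition of morphisms $U_0\to U\to T$. Note that $\ell_T\leq\ell_U\leq\ell_{U_0}$ for such $U$.

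Part (2) below is the factorisation lemma of Bestvina, Guirardel and Horbez, who attribute the idea of turning classes to Los and Lustig.

\begin{thm}[{\cite[\S\S1,3]{BGH}}]\label{thm:BGH}
Let $f,f'$ be optimal morphisms from trees in $cv_N$ to an arational tree $T$.
\begin{enumerate}
\item The set $\mathcal I(f)$ contains trees of arbitrarily small volume.
\item If $f,f'$ have the same turning class, then there is $\varepsilon>0$ such that $\mathcal I(f)$ and $\mathcal I(f')$ contain the same trees of volume $\leq\varepsilon$.
\end{enumerate}
\end{thm}

\subsection{Coding}
Let $T$ be free and arational, and let $f\colon U_0\to T$ be as above. We extract from $\mathcal I(f)$ a sequence of finite sets that does not depend on the scale of $T$.

\begin{defin}
For $v>0$ let
\[
s_f(v)=\sup\{\sys U:U\in\mathcal I(f),\ \vol U<v\}\in(0,v].
\]
A tree $U\in\mathcal I(f)$ is \emph{thick} if $2\sys U>s_f(v)$ for some $v>\vol U$. Let $M(f)$ be the set of simplices that contain a thick tree. For a simplex $\sigma$, let $h_T(\sigma)>0$ be the maximum of $\ell_T$ over the embedded loops of its marked graph.
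\end{defin}

\begin{lemma}\label{lem:tails}
The values of $h_T$ on $M(f)$ form a sequence decreasing to $0$, and the corresponding level sets $M_0(f),M_1(f),\ldots$ are finite. If $f,f'$ have the same turning class, then there is an integer $k$ with $M_i(f)=M_{i+k}(f')$ for all large $i$.
\end{lemma}

\begin{proof}
A thick tree $U$ with $\vol U\geq\eta$ satisfies $\sys U\geq s_f(\eta)/2$ and $\ell_U\leq\ell_{U_0}$. These two inequalities define a compact subset of $cv_N$, so such trees lie in finitely many simplices. On the other hand, there are thick trees of arbitrarily small volume, by the definition of $s_f$. Since $h_T(\sigma)\leq\vol U$ for all $U\in\sigma\cap\mathcal I(f)$, the first assertion follows.

Let $\varepsilon$ be given by Theorem~\ref{thm:BGH}(2). The functions $s_f,s_{f'}$ are non-decreasing and agree on $(0,\varepsilon]$. Hence $f$ and $f'$ have the same thick trees of volume $<\varepsilon$. By the previous paragraph, $M(f)$ and $M(f')$ have finite symmetric difference, which gives the second assertion.
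\end{proof}

The sets $M_i(f)$ are equivariant, and are unchanged when $U_0$ and $T$ are rescaled simultaneously. Fix a basis $a_1,\dots,a_N$ of $F_N$. Let $Z\subset\PAT$ be the Borel set of free trees, which we normalise by $\ell_T(a_1)=1$.

\begin{lemma}\label{lem:borel}
One can choose optimal morphisms $f_T$ from trees in $cv_N$ to $T\in Z$ so that all the maps $T\mapsto M_i(f_T)$ are Borel.
\end{lemma}

\begin{proof}
For $p$ on the axis of $a_1$ in $T$, consider the function $d_p(g)=d(p,gp)$. The set of all pairs $(T,d_p)$ is Borel in $Z\times\R^{F_N}$. Indeed, displacement functions of points in $\R$-trees are characterised by Lyndon's axioms, which are closed (see \cite{Chi}), and the remaining conditions are $\ell_T(g)=\max\{0,d_p(g^2)-d_p(g)\}$ and $d_p(a_1)=1$. The sections of this set are continuous images of $\R$. By the Arsenin--Kunugui theorem \cite[Thm~18.18]{Kec}, we can choose $p=p(T)$ so that $T\mapsto d_p$ is Borel.

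Let $U_0$ be the Cayley tree with edge lengths $d_p(a_i)$. Let $f_T\colon U_0\to T$ send $g$ to $gp$ and be isometric on edges. It is optimal because $p$ lies on the axis of $a_1$.

We claim that $U\in\mathcal I(f_T)$ if and only if there is $u\in U$ with
\begin{equation}\label{eq:factor}
d(u,a_iu)=d_p(a_i)\ \text{ for all }i,\qquad d(u,gu)\geq d_p(g)\ \text{ for all }g\in F_N.
\end{equation}
For necessity, take for $u$ the image of the vertex $1$. Conversely, such $u$ defines a surjective morphism $\phi\colon U_0\to U$ that is isometric on edges. For a point $x$ on a segment $[y,y']$ of an $\R$-tree, and any point $z$, we have
\[
d(x,z)=\max\{d(y,z)-d(y,x),\ d(y',z)-d(y',x)\}.
\]
Applying this twice extends the inequality $d(f_T(x),f_T(z))\leq d(\phi(x),\phi(z))$ from vertices to all $x,z\in U_0$. Hence $f_T$ descends to a map $U\to T$ that is isometric on the images of edges, and so is a morphism. This proves the claim.

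For each simplex $\sigma$, the pairs $(U,u)$ with $U\in\sigma$ form a $\sigma$-compact space, and \eqref{eq:factor} is a closed condition on $(U,u,d_p)$. Thus for all $v,t$, the statement
\[
\mathsf P(\sigma,v,t)\colon\quad\text{some }U\in\sigma\cap\mathcal I(f_T)\text{ has }\vol U<v\text{ and }\sys U>t
\]
is an $F_\sigma$ condition on $d_p$, hence a Borel condition on $T$. We have $s_{f_T}(v)>t$ exactly when $\mathsf P(\sigma,v,t)$ holds for some $\sigma$. Moreover, $\sigma\in M(f_T)$ exactly when there are rational $v,t$ satisfying $\mathsf P(\sigma,v,t)$ and $s_{f_T}(v)<2t$. Since $h_T(\sigma)$ is continuous in $T$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
We start with the orbit equivalence relation $E$ on $Z$. Let $\mathcal M$ be the countable set of nonempty finite sets of simplices. Its elements have finite stabilisers, so $Q=(Z\times\mathcal M)/\Out$ is a standard Borel space. By Lemma~\ref{lem:borel}, we have a Borel map
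\[
c\colon Z\to Q^\N,\qquad c(T)=\big([T,M_i(f_T)]\big)_{i=0}^\infty.
\]
Let $E'$ be the pullback under $c$ of the tail equivalence relation, which identifies sequences that eventually agree up to a shift. Then $E'\subseteq E$, so $E'$ is countable. It is hypersmooth by \cite[Thm~8.1]{DJK}, hence hyperfinite by \cite[Thm~5.1]{DJK}.

Fix $T\in Z$. For $\Phi\in\Out$, translating $f_{\Phi T}$ by $\Phi^{-1}$ and rescaling gives an optimal morphism to $T$, with level sets $\Phi^{-1}M_i(f_{\Phi T})$. If $\Phi$ and $\Psi$ yield the same turning class, then $\Phi T\sim_{E'}\Psi T$ by Lemma~\ref{lem:tails}. Turning classes are $F_N$-invariant, so by (C) there are finitely many of them. Thus $E'$ has finite index in $E$, and $E$ is hyperfinite.

Next, by (B), the set $\PAT\setminus Z$ is covered by countably many Borel sets $Z_\Sigma$, each consisting of the arational trees dual to laminations on a marked surface $\Sigma$ with one boundary component. Duality identifies $Z_\Sigma$ with a Borel subset of $\PML(\Sigma)$. If $T,\Phi T\in Z_\Sigma$, then $\Phi$ preserves the conjugacy class of the boundary subgroup, and so it is induced by a homeomorphism of $\Sigma$ \cite[\S5.7]{ZVC}. It thus suffices to know that the group of all mapping classes of $\Sigma$ acts hyperfinitely on $\PML(\Sigma)$. For orientable $\Sigma$, Theorem~\ref{thm:mod} applies to its subgroup of index two. Otherwise, each homeomorphism has an orientation-preserving lift to the orientation cover $\widetilde\Sigma$. Then the injection $\PML(\Sigma)\to\PML(\widetilde\Sigma)$ maps orbits into orbits, and we apply Theorem~\ref{thm:mod} to $\widetilde\Sigma$. Hence the action on $\PAT$ is hyperfinite.

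Finally, we pass to $\partial\FF$ using the vertices of the fibres in (A), cf.\ \cite[\S7]{GHL}. A tree $T$ fails to be a vertex exactly when $\ell_T=\ell_{T'}+\ell_{T''}$ for some non-homothetic $T',T''$ in its fibre. This is a Borel condition on $(T,T',T'')$ with $\sigma$-compact sections over $T$. By \cite[Thm~18.18]{Kec}, the invariant set $V\subseteq\PAT$ of vertices is Borel. The surjection $V\to\partial\FF$ is finite-to-one, so it has a Borel section $v$. The pullback under $v$ of the orbit equivalence relation on $V$ is hyperfinite. It has finite index in the orbit equivalence relation on $\partial\FF$, since for fixed $z$ the expression $\Phi^{-1}v(\Phi z)$ takes finitely many values.
\end{proof}

\section{Acylindrical actions}\label{sec:acyl}

\subsection{Heights and triples}
Let a countable group $G$ act by isometries on a separable geodesic $\delta$-hyperbolic space $X$ with basepoint $o$. We equip $\partial X$ with a visual metric, which is complete and separable. We extend the Gromov product $(\cdot|\cdot)_x$ to $\partial X$ by taking lower limits. For $\xi\in\partial X$ and $x,y\in X$, let
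\[
\beta_\xi(x,y)=\limsup_{X\ni z\to\xi}\big(d(x,z)-d(y,z)\big),\qquad O_t(y)=\{\xi:\beta_\xi(o,y)\geq t\}.
\]
Both $\beta$ and the Gromov product are $G$-invariant. They are semicontinuous, hence Borel, in the boundary variables. There is $C=C(\delta)$ for which the following standard properties hold.
\begin{enumerate}
\item[(H1)] $|\beta_\xi(x,y)|\leq d(x,y)$ and $|\beta_\xi(x,y)+\beta_\xi(y,z)-\beta_\xi(x,z)|\leq C$.
\item[(H2)] The diameter of $O_t(y)$ tends to $0$ as $t\to\infty$, uniformly in $y$.
\item[(H3)] For each $t$, the interiors of the sets $O_t(y)$ cover $\partial X$.
\end{enumerate}
Here (H2) follows from $(y|z)_o\geq d(o,z)-d(y,z)$. For (H3), take $y$ far from $o$ on a geodesic from $o$ to a point close to the given $\xi$.

\begin{lemma}\label{lem:triples}
If the action is acylindrical, then there is an equivariant Borel map $\theta$ from the set of triples of distinct points of $\partial X$ to $\Prob(G)$.
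\end{lemma}

\begin{proof}
Fix a countable dense $G$-invariant set $X_0\subseteq X$. For $\tau=(\xi,\xi',\xi'')$ and $R\geq0$, let $B_R(\tau)$ be the set of $x\in X_0$ with
\[
(\xi|\xi')_x\leq C_1,\qquad(\xi|\xi'')_x\leq C_1,\qquad|(\xi'|\xi'')_x-R|\leq C_1.
\]
These are the points lying near the leg of the tripod $\tau$ that leads to $\xi$, at distance about $R$ from the centre. By tree approximation, for suitable $C_1,C_2$ depending only on $\delta$, each $B_R(\tau)$ is nonempty and has diameter $\leq C_2$. Also, $d(B_0(\tau),B_R(\tau))\geq R-2C_1$. Fix $R$ so large that acylindricity with $\varepsilon=C_2$ applies at distance $R-2C_1$.

Enumerate representatives of the $G$-orbits in $X_0^2$. Let $(x,y)$ be the first one whose orbit meets $B_0(\tau)\times B_R(\tau)$. The set of $g\in G$ with $gx\in B_0(\tau)$ and $gy\in B_R(\tau)$ is nonempty, and it is finite by acylindricity. Let $\theta(\tau)$ be the uniform measure on this set.
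\end{proof}

\subsection{A reversible walk}
In this subsection we do not use acylindricity. Fix a quasi-invariant probability measure $\mu$ on $\partial X$ and a finite symmetric set $K\subset G$ containing $1$. Put
\[
\mu_s=\frac1{|K|}\min\{\mu,s^{-1}_*\mu\}\quad\text{for }s\in K\setminus\{1\},\qquad\mu_1=\mu-\sum_{s\neq1}\mu_s.
\]
Then $s_*\mu_s=\mu_{s^{-1}}$. The densities $p_s=d\mu_s/d\mu$ are positive almost everywhere and sum to $1$.

Let $\xi_0$ have law $\mu$. Given the past, choose $s_k=s$ with probability $p_s(\xi_{k-1})$, and set $\xi_k=s_k\xi_{k-1}$. The identity $s_*\mu_s=\mu_{s^{-1}}$ shows that each $\xi_k$ has law $\mu$. It also shows that the walk is \emph{reversible}: $(\xi_n,s_n^{-1},\dots,s_1^{-1})$ has the same law as $(\xi_0,s_1,\dots,s_n)$.

Write $g_k=s_k\cdots s_1$ and $\kappa=\max_{s\in K}d(o,so)$, and let
\[
b(j,k)=\beta_{\xi_0}(g_j^{-1}o,g_k^{-1}o),\qquad h_k=b(0,k).
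\]
The law of $b(j,k)$ depends only on $k-j$. By (H1), we have $|b(j,k)|\leq\kappa|k-j|$ and $|b(j,k)-(h_k-h_j)|\leq C$.

The proof of the next lemma uses the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem:drift}
We have $\E\max_{k\leq n}|h_k|=o(n)$.
\end{lemma}

\begin{proof}
Fix $M,J\geq1$. For $1\leq j\leq J$, let
\[
Y_j=\tfrac12\big(b((j-1)M,jM)-b(jM,(j-1)M)\big).
\]
Then $|Y_j|\leq\kappa M$ and $|h_{JM}-\sum_jY_j|\leq2CJ$. Let $u(\xi)=\E(Y_1\mid\xi_0=\xi)$. The variables $Y_j-u(\xi_{(j-1)M})$ are martingale differences, so they are pairwise orthogonal. Reversing time changes the sign of $Y_j$, so the variables $Y_j+u(\xi_{jM})$ are pairwise orthogonal as well. The sum of both families is $2\sum_jY_j+u(\xi_{JM})-u(\xi_0)$. Hence $\|\sum_jY_j\|_2\leq3\kappa M\sqrt J$, and
\[
\frac{\E|h_{JM}|}{JM}\leq\frac{2C}M+\frac{3\kappa}{\sqrt J}.
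\]
Thus for each $\varepsilon>0$ there is $L$ with $\E|h_L|+C\leq\varepsilon L$. Now
\[
\max_{k\leq n}|h_k|\leq\kappa L+C+\sum_{1\leq i\leq n/L}\big(|b((i-1)L,iL)|+C\big),
\]
and the right side has expectation at most $\kappa L+C+\varepsilon n$.
\end{proof}

We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms; see \cite{CT} for the inequalities used below. Let $H_2(\eta)$ be the entropy of the distribution $(\eta,1-\eta)$. Put $w_n=(s_1,\dots,s_n)$ and $e=H(s_1\mid\xi_0)$. By the Markov property $H(w_n\mid\xi_0)=ne$, so
\[
I_n:=I(w_n;\xi_0)=H(w_n)-ne.
\]

\begin{lemma}\label{lem:info}
We have $I_n=o(n)$.
\end{lemma}

The idea is that an observer of the steps $s_k$ can keep track of $\xi_k$ to a fixed precision, provided that a hint is given whenever $h_k$ sets a new record.

\begin{proof}
Let $\varepsilon>0$. Choose a finite Borel partition $\mathcal P$ of $\partial X$ with $H(s_1\mid\mathcal P(\xi_0))\leq e+\varepsilon$, where $\mathcal P(\xi)$ is the part containing $\xi$. Choose $0<\eta<\frac12$ with $H_2(\eta)+\eta\log|\mathcal P|\leq\varepsilon$. In each part choose a compact subset, so that their union $A$ satisfies $\mu(A)\geq1-\eta$. By (H2), there is $t$ such that no set $O_t(y)$ meets two of these compact subsets. By (H3), there are a finite set $F\subset X$ and a Borel map $y\colon A\to F$ with $\xi\in O_{t+2C+1}(y(\xi))$ for all $\xi\in A$.

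Inductively, call a time $k\geq0$ \emph{marked} if $\xi_k\in A$ and $h_k\geq h_j+1$ for all marked $j<k$. Put $r_k=y(\xi_k)$ if $k$ is marked and $r_k=*$ otherwise, and let $r=(r_0,\dots,r_{n-1})$. At most $1+2\max_{k\leq n}|h_k|$ of the times $0,\dots,n-1$ are marked. By Lemma~\ref{lem:drift}, their expected proportion $\rho_n$ tends to $0$. Thus, by subadditivity and concavity of entropy,
\[
H(r)\leq n\big(H_2(\rho_n)+\rho_n\log|F|\big)=o(n).
\]

For $k<n$, let $j$ be the last marked time $\leq k$ and put $y_k=g_kg_j^{-1}r_j$. If there is no such $j$, put $y_k=o$. Note that $y_k$ is a function of $r$ and $w_k$. Suppose that $\xi_k\in A$. Then $j$ exists and $h_k<h_j+1$. By (H1) and invariance,
\[
\beta_{\xi_k}(o,y_k)=\beta_{\xi_0}(g_k^{-1}o,g_j^{-1}r_j)\geq b(k,j)+\beta_{\xi_j}(o,r_j)-C\geq t.
\]
So $\xi_k\in O_t(y_k)$, and $\mathcal P(\xi_k)$ is the unique part meeting $A\cap O_t(y_k)$.

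The event $\xi_k\in A$ has probability at least $1-\eta$, so Fano's inequality gives $H(\mathcal P(\xi_k)\mid y_k)\leq\varepsilon$. Therefore
\[
H(s_{k+1}\mid r,w_k)\leq H(s_{k+1}\mid y_k)\leq H(s_{k+1}\mid\mathcal P(\xi_k))+\varepsilon\leq e+2\varepsilon.
\]
Summing over $k$, we get $H(w_n)\leq H(r)+n(e+2\varepsilon)$. Hence $\limsup I_n/n\leq2\varepsilon$.
\end{proof}

\subsection{From entropy to amenability}

\begin{proof}[Proof of Theorem~\ref{thm:acyl}]
Let $\mu$ be a quasi-invariant probability measure on $\partial X$. Its atoms form an invariant set, so we can treat the atomic and non-atomic cases separately.

In the atomic case it suffices to show that the stabiliser of each $\xi\in\partial X$ is amenable. It has no independent loxodromic elements, so by \cite[Thm~1.1]{Osi} it is virtually cyclic or has bounded orbits. In the latter case it moves all points of a quasi-geodesic ray towards $\xi$ by a uniformly bounded amount, and so it is finite by acylindricity.

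Now let $\mu$ be non-atomic. We verify \eqref{eq:reiter} for a finite symmetric set $K\ni1$, using the associated walk. Fix $n$. Choose $\xi_0',\xi_0''$ so that, conditionally on $w_n$, the points $\xi_0,\xi_0',\xi_0''$ are independent and identically distributed. Put $\tau_k=g_k(\xi_0,\xi_0',\xi_0'')$. Since $w_n$ takes finitely many values, the law of $\tau_0$ is absolutely continuous with respect to $\mu^3$. Thus the three points are almost surely distinct. By reversibility, $(\tau_n,s_n^{-1},\dots,s_1^{-1})$ has the same law as $(\tau_0,s_1,\dots,s_n)$.

Conditional independence gives $I(w_n;\tau_0)\leq3I_n$. Consequently,
\[
ne-2I_n\leq H(w_n\mid\tau_0)=\sum_{k=1}^nH(s_k\mid\tau_0,w_{k-1})\leq\sum_{k=1}^nH(s_k\mid\tau_{k-1}).
\]
Hence the non-negative numbers $i_k=I(s_k;\tau_{k-1}\mid\xi_{k-1})=e-H(s_k\mid\tau_{k-1})$ satisfy $\sum_ki_k\leq2I_n$. By Pinsker's inequality, for each $s\in K$ we have
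\begin{equation}\label{eq:pinsker}
\E\big|\mathbb P(s_k=s\mid\tau_{k-1})-p_s(\xi_{k-1})\big|\leq\sqrt{2i_k}.
\end{equation}

With $\theta$ from Lemma~\ref{lem:triples}, define measures on $\partial X\times G$ by
\[
\nu_k=\E\big(\delta_{\xi_k}\otimes\theta(\tau_k)\big),\qquad\nu_{k,s}=\E\big(\mathbf 1_{s_k=s}\,\delta_{\xi_{k-1}}\otimes\theta(\tau_{k-1})\big).
\]
Since $\theta$ is equivariant, we have $s_*\nu_{k,s}=\E(\mathbf 1_{s_k=s}\,\delta_{\xi_k}\otimes\theta(\tau_k))$ for the diagonal action. Thus \eqref{eq:pinsker} and its time reversal give, in the total variation norm,
\[
\|\nu_{k,s}-p_s\nu_{k-1}\|\leq\sqrt{2i_k},\qquad\|s_*\nu_{k,s}-p_{s^{-1}}\nu_k\|\leq\sqrt{2i_{n+1-k}}.
\]
Let $\nu=\frac1n\sum_{k=1}^n\nu_k$. Averaging over $k$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:final}
\|s_*(p_s\nu)-p_{s^{-1}}\nu\|\leq\frac2n+4\sqrt{I_n/n}.
\end{equation}

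The first marginal of $\nu$ is $\mu$, so $\nu=\int\delta_\xi\otimes m_n(\xi)\,d\mu(\xi)$ for a Borel map $m_n\colon\partial X\to\Prob(G)$. Since $s_*\mu_s=\mu_{s^{-1}}$, the left side of \eqref{eq:final} equals
\[
\int\|s\,m_n(\xi)-m_n(s\xi)\|_1\,d\mu_s(\xi).
\]
By Lemma~\ref{lem:info}, this tends to $0$ as $n\to\infty$. The integrand is bounded by $2$ and $\mu\ll\mu_s$, so the integral with respect to $\mu$ tends to $0$ as well. This proves \eqref{eq:reiter}.
\end{proof}

\end{document}
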